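\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{On Spectral Sparsification for Row-Sparse Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tall matrix can be approximated spectrally by a small reweighted subset of its rows. With two nonzeros per row, as in a graph, such a subset can be found in nearly linear time. With three or more, the known worst-case algorithms pay for a general linear solve, at a cost quadratic in the number of columns. In this paper, we remove that cost. For every fixed $k$ and $\delta>0$, and every real $m\times n$ matrix with at most $k$ nonzeros per row, we compute leverage score overestimates with sum $O(nm^{\delta}\log^{C}\kappa)$ in $O(m^{1+\delta}\log^{C}\kappa)$ arithmetic operations. Here $\kappa$ is a regularized condition number and $C$ depends only on $k$ and $\delta$. The algorithm, which we call \emph{repeated refitting}, turns nearly cancelling combinations of columns into new sparse columns. It yields almost-linear time sparsifiers for all row-sparse matrices, including the up-Laplacians of simplicial complexes. It also finds, to high accuracy and in almost-linear time, a linear dependency among polynomially more sparse vectors than dimensions.
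\end{abstract}

\section{Introduction}

Matrices with few nonzeros per row arise throughout large-scale computation. Each row may describe an edge of a graph, a face of a simplicial complex, a bar of a truss, or an observation in a regression with several fixed effects. When an $m\times n$ matrix $A$ of this kind has many more rows than columns, one would like to discard most rows and still preserve $\|Ax\|$ for every $x$. Sampling rows in proportion to their leverage scores does so. The difficulty is computational, because the scores are defined through the inverse of $A^{\top}A$.

The number $k$ of nonzeros per row marks a sharp divide. For $k=2$, fast solvers and expander decompositions both lead to sparsifiers in nearly linear time. For $k=3$, neither tool is available. Linear systems with three nonzeros per row are as hard as general sparse systems, and a highly connected sparsity pattern can carry polynomially many tiny singular values. To our knowledge, the best worst-case running time for sparsification with $k\ge3$ is $\widetilde O(m+n^{2})$. It is almost linear only when $m$ is about $n^{2}$ or larger.

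The main contribution of this paper is an algorithm that runs in almost-linear time for every $m$ and every fixed $k$. Theorem \ref{thm:main} computes upper bounds on the leverage scores, with sum $O(nm^{\delta}\log^{C}\kappa)$, in $O(m^{1+\delta}\log^{C}\kappa)$ operations. Neither the sparsity pattern nor the coefficients are restricted. For a polynomially conditioned matrix with $m=n^{1.1}$, for instance, the exponent of $n$ in the running time falls from $2$ to any number above $1.1$. Sparsification thus does not have to wait for faster sparse solvers.

The obstacle to estimating leverage scores is cancellation: a combination of columns can be far shorter than its terms. We first extract a large set of rows on which certain random walks mix. On such a set, all cancellation is confined to subspaces of small dimension, each attached to a connected component of a part of the sparsity pattern. We add these subspaces to the matrix as new, separately normalized columns. One such refit halves the unexplained part of every coefficient vector, so logarithmically many refits resolve all scales. The scores are then bounded by the squared row norms of the enlarged matrix. The same factorization produces linear dependencies among the rows (Corollary \ref{cor:dep}).

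The result is asymptotic. Its constants grow very rapidly with $k$ and $1/\delta$, the sparsifier has $nm^{\delta}$ rather than $n\log n$ rows (up to the factors in $\kappa$ and the accuracy), and we count arithmetic operations rather than bit operations.

\paragraph{Literature Review}

\citet{st11} introduce spectral sparsifiers of graphs and construct them in nearly linear time by graph decomposition. \citet{ss11} sample by effective resistances, computed with a Laplacian solver. Fast solvers extend to two-sparse matrices \citep{ds08} and to connection Laplacians \citep{klpss16}. The closest work to ours is that of \citet{jkls25} and \citet{jlsz26}. They decompose a two-sparse matrix into pieces with a single small eigenvalue, and the latter paper maintains sparsifiers dynamically. For $k=2$ their bounds are better than ours. We differ in allowing any fixed $k$, where the number of small eigenvalues in a piece can be a power of $n$.

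For general matrices, row sampling takes input-sparsity time plus the cost of dense algebra in dimension $n$ \citep{cw13,lmp13,clmmps15}. The dense step can be replaced by sparse linear solves \citep{clmmps15,gpv21}. After the work of \citet{pv21} and \citet{nie22}, \citet{kelner26} solves well-scaled sparse systems in $\widetilde O(n^{2})$ bit operations, which matches the conjugate gradient method in exact arithmetic. This is the source of the bound $\widetilde O(m+n^{2})$. \citet{kz17} and \citet{dkpz22} show that mild generalizations of graph Laplacians, including the Laplacians of $2$-complexes, are complete for sparse linear systems.

\citet{opw17} sparsify simplicial complexes by generalized effective resistances. \citet{ssgt25} identify the computation of these resistances as the bottleneck. They estimate them by polynomial approximation of local spectral densities and report a cost of order $m^{4}/n^{3}$ at fixed accuracy. A polynomial filter needs degree polynomial in the condition number to separate the smallest nonzero eigenvalue from zero, whereas our bounds are polylogarithmic in it.

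Several ingredients of our proof come from elsewhere. The principle that a graph with many large eigenvalues has small sets that retain a random walk is due to \citet{abs15}, and the truncated walks are those of \citet{st13}. Our inclusion--exclusion over groups of columns is a regularized form of the decomposition of \citet{hoeffding48} and \citet{es81}. We find low-rank subspaces by the randomized power method \citep{hmt11}. Adding nearly null vectors, cut into local parts, as new columns is the idea of adaptive algebraic multigrid \citep{brezina04}, and passing through scales geometrically appears in \citet{lmp13}.

\paragraph{Notation}

We write $[k]=\{1,\dots,k\}$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_{\mathrm F}$ is the Frobenius norm, and $\preceq$ is the positive semidefinite (PSD) order. Row $e$ of a matrix $W$ is $W_{e\cdot}$. For a set $D$ of rows, $I_D$ is the diagonal projector onto $D$ and $A_D$ is the corresponding submatrix of $A$. The vector $1_u$ is the $u$-th coordinate vector. Constants in $O(\cdot)$, and the constants $C$ and $c>0$, depend only on $k$ and the fixed exponents, and may change between occurrences. $\widetilde O$ also hides logarithmic factors. ``With high probability'' (w.h.p.) means with probability at least $1-m^{-a}$ for any constant $a$ chosen in advance. It applies to both the output and the running time.

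\bigskip
Section \ref{sec:simple} sets up the problem and treats matrices without cancellation. Section \ref{sec:general} develops repeated refitting for arbitrary row-sparse matrices. Section \ref{sec:app} derives sparsifiers and linear dependencies, and Section \ref{sec:conc} concludes. All proofs are in the Technical Appendix.

\section{Row Sampling without Cancellation}\label{sec:simple}

This section isolates the elementary bound behind our estimates, and shows what goes wrong when it is applied to the original columns.

\subsection{Model}

\begin{assumption}\label{ass}
The matrix $A\in\mathbb R^{m\times n}$, with $m\ge n$, has rows $a_e^{\top}$, $e\in[m]$. Each row has at most $k$ nonzeros, where $k\ge2$ is fixed.
\end{assumption}

Listing the nonzeros of each row in any order, and padding with zero coefficients, we write
\[
a_e^{\top}x=\sum_{j=1}^{k}a_{ej}\,x_{v_j(e)} .
\]
We call $j$ a \emph{position}. The input consists of these lists and a number $\lambda>0$. The \emph{leverage score} of row $e$ is
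\begin{equation}\label{eq:lev}
\tau_e=a_e^{\top}(A^{\top}A+\lambda I)^{-1}a_e
=\max_{x\ne0}\frac{(a_e^{\top}x)^{2}}{\|Ax\|^{2}+\lambda\|x\|^{2}}\le1 .
\end{equation}
If $\lambda$ is at most the smallest nonzero eigenvalue of $A^{\top}A$, then $\tau_e$ is within a factor $2$ of the unregularized score. Put
\[
\kappa=2+\|A\|_{\mathrm F}^{2}/\lambda,\qquad T=\lceil\log_2\kappa\rceil .
\]
Arithmetic operations, comparisons, square roots and uniform or Gaussian random draws have unit cost.

\subsection{Leverage Scores}

Suppose that some rows of $A$ can be expressed through another matrix $W$, with coefficients that are not much larger than the vector they represent. The row norms of $W$ then control the scores.

\begin{theorem}\label{thm:bound}
Let $D\subseteq F\subseteq[m]$, and suppose that
\begin{equation}\label{eq:fact}
I_DA_F=W(LA_F+Z)
\end{equation}
for matrices $W,L,Z$ with $\|Z\|\le\sqrt\lambda$. Then $\tau_e\le(1+\|L\|^{2})\|W_{e\cdot}\|^{2}$ for all $e\in D$.
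\end{theorem}

\begin{example}\label{ex:easy}
Suppose that $\|Ax\|^{2}\ge c\sum_{e,j}a_{ej}^{2}x_{v_j(e)}^{2}$ for all $x$, so that nothing cancels. Split each column of $A$ according to the positions of its entries, and let $W$ consist of the normalized parts. Then \eqref{eq:fact} holds with $D=F=[m]$, $Z=0$ and $\|L\|^{2}\le1/c$. The resulting estimates sum to at most $(1+1/c)kn$ and take linear time to compute.
\end{example}

\begin{example}\label{ex:hard}
Let $k=3$, index the rows by $(p,q,r)\in[\nu]^{3}$, and let the row $(p,q,r)$ compute $x^{(1)}_{qr}+x^{(2)}_{pr}+x^{(3)}_{pq}$. The pattern is highly connected. Yet for each $r$, setting $x^{(1)}_{\cdot r}=1$ and $x^{(2)}_{\cdot r}=-1$ gives a null vector. A small perturbation of the coefficients can turn these into order $\sqrt n$ tiny singular values, whose left singular vectors depend on the perturbation.
\end{example}

In Example \ref{ex:hard}, each of the displayed null vectors belongs to one connected component of the pattern formed by positions $1$ and $2$. We will show that, on a large set of rows of any matrix, components of this kind account for all cancellation.

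\section{Row Sampling with Cancellation}\label{sec:general}

We now construct \eqref{eq:fact} for an arbitrary matrix satisfying Assumption \ref{ass}. Fix $\delta_0\in(0,1)$. In Theorems \ref{thm:mix}--\ref{thm:fact} we assume that $m$ exceeds a suitable constant and that $T\le m$. The remaining cases of the main theorem are trivial.

\subsection{Mixing Pieces}

Let $F\subseteq[m]$ and $\emptyset\ne S\subseteq[k]$. Join $e,e'\in F$ if $v_j(e)=v_j(e')$ for some $j\in S$. The connected components are the \emph{$S$-cells} of $F$, and $\cC_S(e)$ is the one that contains $e$. There are at most $n$ of them. If $R\subseteq S$, every $R$-cell lies in an $S$-cell. Replacing $F$ by a subset can only shrink the cells.

Let $H_S$ be the orthogonal projector on $\mathbb R^{F}$ that averages a vector over each $S$-cell. For $D\subseteq F$ define
\[
H_S^{D}=I_DH_SI_D,\qquad Y^{D}_{R,R'}=H_R^{D}H_{R'}^{D}H_R^{D}.
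\]
The matrix $Y^{D}_{R,R'}$ is PSD, has nonnegative entries and has row sums at most one. Its entries increase with $D$. It describes a random walk that is stopped when it leaves $D$.

Given constants $\rho_2,\dots,\rho_k\in(0,1)$, put
\[
J_\ell=\big\lceil 2^{k+3}/(\delta_0\rho_\ell)\big\rceil,\qquad s_\ell=3^{J_\ell}.
\]
Call $R,R'\subseteq[k]$ \emph{incomparable} if neither contains the other. A pair $(F,D)$ with $D\subseteq F$ and $|D|\ge|F|/2$ is a \emph{mixing piece} if, for all incomparable $R,R'$, with $S=R\cup R'$ and $\ell=|S|$,
\begin{equation}\label{eq:mix}
\big(Y^{D}_{R,R'}\big)^{s_\ell}(e,e)\le\frac{m^{\rho_\ell}}{|\cC_S(e)|}\qquad\text{for all }e\in D .
\end{equation}

\begin{theorem}\label{thm:mix}
Given a nonempty $E\subseteq[m]$, one can find w.h.p., in $O(m^{1+\delta_0})$ operations, a mixing piece $(F,D)$ with $F\subseteq E$ and $|F|\ge c\,m^{-\delta_0}|E|$.
\end{theorem}

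\begin{remark}
This step does not look at the coefficients of $A$. Condition \eqref{eq:mix} does not ask for a spectral gap. It says that a walk of constant length returns to its start at most $m^{\rho_\ell}$ times as often as a uniform draw from the cell would.
\end{remark}

\subsection{Refitting}\label{sec:refit}

Fix a mixing piece $(F,D)$. Appendix \ref{app:gen} specifies a constant $\gamma>0$ and a polynomial $\varphi(z)\approx1/(\gamma+z)$, both depending only on $k$. It also specifies the exponents $\rho_\ell$ and integers $b_1\le\dots\le b_k$. We set
\[
K_\ell=2^{k+4}T^{2}b_\ell,
\]
and the choices guarantee $K_k=O(m^{\delta_0}T^{C})$.

A \emph{dictionary} is a matrix $W$ whose rows are indexed by $F$ and vanish outside $D$. It has one block of columns $W_S$, possibly empty, for each nonempty $S\subseteq[k]$, and $\|W_S\|\le1$. Each column of $W_S$ is assigned to one $S$-cell and is supported in it, and a cell $\cC$ receives at most $|\cC|$ columns. The \emph{width} of $W_S$ is the largest number of columns assigned to one cell. The dictionary is \emph{flat} if
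\begin{equation}\label{eq:flat}
\|(W_S)_{e\cdot}\|^{2}\le\frac{K_{|S|}}{|\cC_S(e)|}\qquad\text{for all $S$ and all }e\in F .
\end{equation}

Let $\cY=\bigoplus_S\cY_S$ be the coefficient space of $W$, and let $P_S$ project onto $\cY_S$. The Gram matrix $\Gamma=W^{\top}W$ satisfies $\Gamma\preceq2^{k}I$. For $U\subseteq[k]$ put $P_{\le U}=\sum_{R\subseteq U}P_R$ and $P_{<U}=\sum_{R\subsetneq U}P_R$, and define
\begin{gather}
G_U=P_{\le U}\,\varphi(P_{\le U}\Gamma P_{\le U})\,P_{\le U},\qquad
G_U^{-}=P_{<U}\,\varphi(P_{<U}\Gamma P_{<U})\,P_{<U},\label{eq:G}\\
X_S=G_S^{-}+\sum_{U\subsetneq S}(-1)^{|S\setminus U|}G_U,\qquad
N_S=(I-G_S^{-}\Gamma)P_S .\label{eq:XN}
\end{gather}
Here $G_\emptyset=0$, and $X_S=0$ when $|S|=1$. The matrix $G_U$ approximately performs ridge regression on the blocks below $U$. The matrix $X_S$ is the interaction among the lower blocks that requires all positions in $S$. The columns of $WN_S$ are the residuals of $W_S$ after regression on the lower blocks.

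For an $S$-cell $\cC$, let $\cY_{S,\cC}$ be spanned by the coordinates of those columns of the blocks $W_R$, $R\subseteq S$, that are assigned to cells inside $\cC$. Distinct cells are disjoint, so $P_{\le S}\Gamma P_{\le S}$, $X_S$ and $N_S$ are block diagonal with respect to these subspaces. A \emph{refit} performs two steps for every $S$.

\begin{enumerate}
\item Draw a standard Gaussian matrix $\Omega$ with $b_{|S|}$ columns and compute $X_S^{p}\Omega$, where $p$ is a large multiple of $\log m$. Let $\Pi_S$ be the orthogonal projector onto the span of the restrictions of these columns to the subspaces $\cY_{S,\cC}$.
\item For each $S$-cell $\cC$, compute an orthonormal basis of $W\Pi_S\cY_{S,\cC}+WN_S\cY_{S,\cC}$. These bases are the columns of the new block $W_S^{+}$.
\end{enumerate}

\begin{theorem}\label{thm:refit}
Let $W$ be a flat dictionary in which each $W_S$ has width at most $2Tb_{|S|}$. A refit takes $O(mK_k^{2}\log m)$ operations and increases the width of block $S$ by at most $b_{|S|}$. W.h.p.\ there are matrices $\Phi$ and $\Psi$ such that
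\begin{equation}\label{eq:contract}
W=W^{+}(\Phi W+\Psi),\qquad\|\Phi\|\le4^{k},\qquad\|\Psi\|\le1/2 .
\end{equation}
They and their transposes can be applied to a vector in $O(mK_k)$ operations.
\end{theorem}

\begin{remark}
Equation \eqref{eq:contract} says that a vector $Wy$ has a new coefficient vector of norm at most $4^{k}\|Wy\|+\|y\|/2$. It matters that the width grows additively. The old block $W_S$ is replaced by its residual, and the number of added columns is determined by the lower blocks alone.
\end{remark}

\subsection{Repeated Refitting}

A refit may destroy flatness. To \emph{prune} a dictionary is to set to zero, in all blocks, every row that violates \eqref{eq:flat} for some $S$. Pruned rows are given up for the current piece.

The initial dictionary is that of Example \ref{ex:easy}. The block $W_{\{j\}}$ contains, for each $\{j\}$-cell $\cC$, the vector $(a_{ej})_{e\in\cC\cap D}$ normalized to unit length, unless this vector is zero. The other blocks are empty. \emph{Repeated refitting} prunes this dictionary and then performs $T$ rounds, each a refit followed by pruning.

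\begin{theorem}\label{thm:fact}
Given a nonempty $E\subseteq[m]$, repeated refitting on the piece of Theorem \ref{thm:mix} returns w.h.p., in $O(m^{1+2\delta_0}T^{C}\log m)$ operations, sets $D^{*}\subseteq F\subseteq E$ and a matrix $W$ vanishing outside $D^{*}$ such that:
\begin{enumerate}
\item[(a)] $|D^{*}|\ge c\,m^{-\delta_0}|E|$ and $\|W\|_{\mathrm F}^{2}=O(nm^{\delta_0}T^{C})$;
\item[(b)] $I_{D^{*}}A_F=W(LA_F+Z)$ for matrices $L$ and $Z$ with $\|L\|\le2\cdot4^{k}$ and $\|Z\|\le\sqrt\lambda$.
\end{enumerate}
The matrices $W^{\top}$ and $L^{\top}$ can be applied to a vector in $O(m^{1+\delta_0}T^{C})$ operations.
\end{theorem}

Theorem \ref{thm:bound} now bounds the scores of the rows in $D^{*}$. Removing these rows from $E$ and starting again gives our main result.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\delta>0$ there are a constant $C$ and a randomized algorithm with the following property. Given $A$ satisfying Assumption \ref{ass} and $\lambda>0$, w.h.p.\ it performs $O(m^{1+\delta}T^{C})$ operations and returns numbers $\widehat\tau_1,\dots,\widehat\tau_m$ with
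\[
\widehat\tau_e\ge\tau_e\quad\text{for all }e,\qquad\sum_{e=1}^{m}\widehat\tau_e=O(nm^{\delta}T^{C}).
\]
\end{theorem}

\begin{remark}
The estimates are upper bounds, and an individual $\widehat\tau_e$ may be much larger than $\tau_e$. Sampling needs nothing more, and this is why the algorithm can avoid solving systems in $A^{\top}A$. The factor $T^{C}$ is $m^{o(1)}$ whenever $\kappa\le\exp(m^{o(1)})$.
\end{remark}

\section{Applications}\label{sec:app}

Sampling by the estimates of Theorem \ref{thm:main} gives a spectral sparsifier.

\begin{corollary}\label{cor:sparse}
Fix $k$ and $\delta>0$. Under Assumption \ref{ass}, for any $\varepsilon\in(0,1/2)$ one can compute w.h.p., in $O(m^{1+\delta}T^{C})$ operations, a matrix $\widetilde A$ made of $O(\varepsilon^{-2}nm^{\delta}T^{C})$ rescaled rows of $A$ such that
\[
(1-\varepsilon)(A^{\top}A+\lambda I)\preceq\widetilde A^{\top}\widetilde A+\lambda I\preceq(1+\varepsilon)(A^{\top}A+\lambda I).
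\]
If $\lambda$ is at most the smallest nonzero eigenvalue of $A^{\top}A$, then also
\[
(1-2\varepsilon)A^{\top}A\preceq\widetilde A^{\top}\widetilde A\preceq(1+2\varepsilon)A^{\top}A .
\]
\end{corollary}

\begin{example}
The up-Laplacian on the $d$-faces of a weighted simplicial complex is $A^{\top}A$, where $A$ has one row with $d+2$ nonzeros for each $(d+1)$-face. For fixed $d$, Corollary \ref{cor:sparse} computes a reweighted subcomplex that approximates it in the sense of \citet{opw17}. No geometric or topological condition is needed.
\end{example}

\begin{example}
In a least squares problem whose design has $k$ nonzeros per row, append the response as a further column. Corollary \ref{cor:sparse}, with $k+1$ in place of $k$, selects weighted observations that approximate the residual sum of squares at every coefficient vector. This covers regressions with any fixed number of crossed fixed effects.
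\end{example}

The factorization in Theorem \ref{thm:fact} also solves homogeneous systems that are underdetermined by a polynomial factor. For an incidence matrix, the task is to find a circulation. For $k\ge3$, the general solvers cited above take quadratic time.

\begin{corollary}\label{cor:dep}
For every $k$ and $\delta>0$ there is a constant $C$ with the following property. If Assumption \ref{ass} holds and $m\ge Cnm^{\delta}T^{C}$, then one can compute w.h.p., in $O(m^{1+\delta}T^{C})$ operations, a unit vector $w\in\mathbb R^{m}$ with $\|A^{\top}w\|\le\sqrt\lambda$.
\end{corollary}

The running time is polylogarithmic in the accuracy $\|A\|_{\mathrm F}/\sqrt\lambda$ and does not depend on the small singular values of $A$.

\section{Conclusion}\label{sec:conc}

We have shown that matrices with a bounded number of nonzeros per row can be sparsified in almost-linear time, although no subquadratic algorithm is known for solving linear systems in them. After a combinatorial decomposition of the rows, cancellation among the columns lives in small subspaces attached to cells. Repeated refitting finds these subspaces one scale at a time.

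Several questions remain. Our parameters are nested through $k$ exponentials, so the method is not practical as it stands. We do not know whether $\widetilde O(n)$ rows can be reached in the same time, or whether the dependence on $\kappa$ can be removed. A finite-precision analysis, and a dynamic version in the manner of \citet{jlsz26}, are also open.

\appendix
\numberwithin{equation}{section}

\section{Technical Appendix}

\subsection{Proofs in Section \ref{sec:simple}}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
For $e\in D$, equation \eqref{eq:fact} and the Cauchy--Schwarz inequality give
\[
(a_e^{\top}x)^{2}\le\|W_{e\cdot}\|^{2}\big(\|L\|\|Ax\|+\sqrt\lambda\|x\|\big)^{2}
\le\|W_{e\cdot}\|^{2}(1+\|L\|^{2})\big(\|Ax\|^{2}+\lambda\|x\|^{2}\big).
\]
Now use \eqref{eq:lev}.
\end{proof}

\subsection{Proofs in Section \ref{sec:general}}\label{app:gen}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
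Start with $F=E$. In each pass we compute the cells of $F$ and test every ordered incomparable pair. If all pairs pass, we stop. Otherwise we shrink $F$ and begin a new pass. Let $z_S$ be the largest size of an $S$-cell of the current $F$.

\medskip\noindent\emph{The test.}
Fix $(R,R')$, and let $S=R\cup R'$, $\rho=\rho_{|S|}$, $J=J_{|S|}$ and $\beta=1/(2\cdot4^{k}J)$. We omit the subscript $R,R'$ of $Y$. Put $D_0=F$ and $\mu_0=1$.

For $i=1,\dots,J$, estimate each diagonal entry of $(Y^{D_{i-1}})^{3^{i}}$ by a number between its true value and twice that value. To do so, note that $Y^{D}=V^{\top}V$ with $V=H_{R'}H_R^{D}$. The entries in question are therefore the squared column norms of $V(Y^{D})^{(3^{i}-1)/2}$ with $D=D_{i-1}$. Multiplying the transpose of this matrix by $O(\log m)$ Gaussian vectors gives the estimates w.h.p., in $O(m\log m)$ operations.

Obtain $D_i$ from $D_{i-1}$ by removing the $\lfloor\beta|F|\rfloor$ rows with the largest estimates, and let $\mu_i$ be the largest remaining estimate. Then
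\begin{equation}\label{eq:test}
\max_{e,e'}\,(Y^{D_i})^{3^{i}}(e,e')\le\mu_i,\qquad
\tr\,(Y^{D_{i-1}})^{3^{i}}\ge\beta|F|\mu_i/2 .
\end{equation}
The first bound holds on the diagonal by monotonicity in $D$, and off the diagonal because the matrix is PSD. It also holds for $i=0$. The second bound holds because at least $\beta|F|$ rows have an estimate of at least $\mu_i$.

The pair passes if $\mu_i\le m^{\rho}/z_S$ for some $i\in\{0,\dots,J\}$. The diagonal entries of the powers of a PSD contraction decrease with the power. Hence, for a passing pair, \eqref{eq:mix} holds for every $D\subseteq D_J$. If all pairs pass, let $D$ be the intersection of their sets $D_J$. There are at most $4^{k}$ pairs, so $|D|\ge|F|/2$, and $(F,D)$ is a mixing piece.

\medskip\noindent\emph{A failed test yields many small sets.}
Suppose that the pair fails. Then $\mu_J>1/m$, so some $i<J$ has $\mu_{i+1}\ge m^{-1/J}\mu_i$. Put
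\[
\mu=\mu_i,\qquad t=3^{i},\qquad Y=Y^{D_i},\qquad\zeta=\beta m^{-1/J}/2,\qquad\alpha=\zeta\mu/4 .
\]
By \eqref{eq:test}, the entries of $Y^{t}$ are at most $\mu$, and $\tr Y^{3t}\ge\zeta\mu|F|$. Failure also gives $1/\mu\le m^{-\rho}z_S$. For $u\in D_i$ define
\[
f_u=H_RY^{t}1_u,\qquad g_u=H_{R'}I_{D_i}H_RY^{2t-1}1_u .
\]
The vector $f_u$ is constant on $R$-cells, and $g_u$ is constant on $R'$-cells. Since $2t-1\ge t$, both have entries in $[0,\mu]$. The arrays $(f_u(e))$ and $(g_u(e))$ have row and column sums at most one. Moreover, $Y^{3t}(u,u)=f_u^{\top}I_{D_i}g_u$, so
\[
\sum_{u,e}f_u(e)g_u(e)\ge\zeta\mu|F| .
\]
The pairs $(u,e)$ with $f_u(e)<\alpha$ or $g_u(e)<\alpha$ contribute at most $2\alpha|F|=\zeta\mu|F|/2$. Every other pair contributes at most $\mu^{2}$. Thus at least $\zeta|F|/(2\mu)$ pairs have both values at least $\alpha$.

Each of $f_u$ and $g_u$ is obtained from $1_u$ by at most $6t$ averaging steps, interleaved with restrictions to $D_i$. After each averaging step, discard the cells whose common value is below $\alpha/(12t)$ before writing them out. Every intermediate vector has sum at most one, hence support of size at most $12t/\alpha$. The truncated computation therefore costs $O(1/\alpha)$. None of the steps increases the maximum norm of an error, so the results satisfy
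\[
f_u-\alpha/2\le\widehat f_u\le f_u,\qquad g_u-\alpha/2\le\widehat g_u\le g_u .
\]
Let $O_u=\{e:\widehat f_u(e)\ge\alpha/2\}$ and $O'_u=\{e:\widehat g_u(e)\ge\alpha/2\}$. These are unions of $R$-cells and of $R'$-cells, respectively. Each has at most $2/\alpha$ rows. Each row lies in at most $2/\alpha$ of the sets $O_u$ and at most $2/\alpha$ of the sets $O'_u$. Finally,
\[
\sum_u|O_u\cap O'_u|\ge\zeta|F|/(2\mu).
\]

\medskip\noindent\emph{Shrinking $F$.}
Sample each $u\in D_i$ independently with probability $\alpha/8$, and compute $O_u$ and $O'_u$ for the sampled $u$ only. Keep a row $e$, with label $u$, if $u$ is sampled, $e\in O_u\cap O'_u$, and $e\notin O_{u'}\cup O'_{u'}$ for every other sampled $u'$. For $e\in O_u\cap O'_u$, this event has probability at least
\[
\frac\alpha8\Big(1-\frac4\alpha\cdot\frac\alpha8\Big)=\frac{\alpha}{16},
\]
and the events for different labels are disjoint. The expected number of kept rows is thus at least $\zeta^{2}|F|/128$. With probability at least $\zeta^{2}/256$, at least $\zeta^{2}|F|/256$ rows are kept. Run $O(\zeta^{-2}\log m)$ trials, and replace $F$ by the largest kept set.

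W.h.p.\ every trial samples $O(\alpha|F|+\log m)$ rows. Since $1/\alpha\le4|F|/\zeta$, all trials together cost $O(m\zeta^{-3}\log^{2}m)$. This is $O(m^{1+\delta_0})$ by the choice of $J$.

Two kept rows that share a column in a position $j\in S$ were in the same $R$-cell or in the same $R'$-cell. They therefore have the same label. Consequently every new $S$-cell lies in a single $O_u$, and has size at most
\[
2/\alpha\le16\beta^{-1}m^{1/J-\rho}z_S\le m^{-\rho/2}z_S
\]
for large $m$, because $1/J\le\rho/4$. No $z_U$ ever increases. As $1\le z_S\le m$, each $S$ causes at most $2/\rho_{|S|}$ shrinking steps, so there are $O(1)$ passes. Each such step keeps a fraction at least $c\,m^{-2/J_{|S|}}$ of the rows. The total loss in the exponent is at most $\sum_{|S|\ge2}4/(\rho_{|S|}J_{|S|})\le\delta_0$.
\end{proof}

We turn to Theorem \ref{thm:refit}. The first lemma is deterministic and does not use mixing or flatness. Set $\gamma=2^{-4k-4}$.

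\begin{lemma}\label{lem:contract}
There is $\eta\in(0,1)$, depending only on $k$, with the following property. If $|\varphi(z)-(\gamma+z)^{-1}|\le\eta$ on $[0,2^{k}]$ and $\|(I-\Pi_S)X_S\|\le\eta$ for all $S$, then \eqref{eq:contract} holds.
\end{lemma}

\begin{proof}
In this proof, implied constants depend only on $k$, and not on $\eta$ or $\varphi$. A star marks the matrices in \eqref{eq:G} and \eqref{eq:XN} formed with $(\gamma+z)^{-1}$ in place of $\varphi$. Each has norm $O(1)$ and differs from its unstarred version by $O(\eta)$. Define
\[
B_S^{*}=\sum_{U\subseteq S}(-1)^{|S\setminus U|}G_U^{*},\qquad B_S=\Pi_SX_S+N_SG_S .
\]
By M\"obius inversion, $\sum_SB_S^{*}=G^{*}_{[k]}=(\gamma I+\Gamma)^{-1}$. The singular value decomposition of $WP_{\le U}$ gives $\|WG_U^{*}W^{\top}\|\le1$ and $\|\gamma WG_U^{*}\|\le\sqrt\gamma$. Hence
\begin{equation}\label{eq:Bstar}
\|WB_S^{*}W^{\top}\|\le2^{k},\qquad\|\gamma WB_S^{*}\|\le2^{k}\sqrt\gamma .
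\end{equation}

The vector $y=G_S^{*}v$ solves $P_{\le S}(\gamma I+\Gamma)y=P_{\le S}v$. The equations in the range of $P_{<S}$ say that $P_{<S}y=G_S^{-*}(v-\Gamma P_Sy)$. Therefore $G_S^{*}=G_S^{-*}+N_S^{*}G_S^{*}$, and so $B_S^{*}=X_S^{*}+N_S^{*}G_S^{*}$. It follows that $\|B_S-B_S^{*}\|=O(\eta)$, and that
\[
\Delta:=I-\sum_SB_S(\gamma I+\Gamma)\qquad\text{satisfies}\qquad\|\Delta\|=O(\eta).
\]

Let $N=\sum_SN_S$. The matrix $I-N$ maps each $\cY_S$ into the sum of the $\cY_R$ with $R\subsetneq S$. Thus $(I-N)^{k}=0$, and $N^{-1}=\sum_{i<k}(I-N)^{i}$ has norm $O(1)$. We obtain the exact identity
\begin{equation}\label{eq:ident}
I=\sum_S\Big(B_SW^{\top}W+\gamma B_S+N_SN^{-1}\Delta\Big).
\end{equation}
The ranges of $WB_S$ and $WN_S$ lie in the range of $W_S^{+}$, whose columns are orthonormal. Define $\Phi$ and $\Psi$ by stacking the blocks
\begin{equation}\label{eq:PhiPsi}
\Phi_S=(W_S^{+})^{\top}WB_SW^{\top},\qquad
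\Psi_S=(W_S^{+})^{\top}W\big(\gamma B_S+N_SN^{-1}\Delta\big).
\end{equation}
Multiplying \eqref{eq:ident} on the left by $W$ gives $W=W^{+}(\Phi W+\Psi)$. By \eqref{eq:Bstar},
\[
\|\Phi\|\le2^{3k/2}+O(\eta),\qquad\|\Psi\|\le2^{3k/2}\sqrt\gamma+O(\eta)\le\tfrac14+O(\eta).
\]
Choose $\eta$ so that both $O(\eta)$ terms are at most $1/4$.
\end{proof}

Fix this $\eta$ and a polynomial $\varphi(z)=\sum_{i<h}\varphi_iz^{i}$ as in Lemma \ref{lem:contract}. Put
\[
c_\varphi=\sum_{i<h}2^{k(i+1)}(1+|\varphi_i|),\qquad
\theta=\frac{\eta}{2c_\varphi(h+2)},\qquad
j_s=\lceil\theta^{-2s-2}\rceil .
\]
The numbers $h$, $c_\varphi$ and $\theta$ depend only on $k$. The exponents are chosen from the top down, with $s_\ell$ determined by $\rho_\ell$ as in Section \ref{sec:general}:
\[
\rho_k=\delta_0/2,\qquad\rho_{\ell-1}=\rho_\ell/(20hs_\ell).
\]
The widths are then chosen from the bottom up, with $K_\ell=2^{k+4}T^{2}b_\ell$:
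\begin{equation}\label{eq:b}
b_1=j_1,\qquad
b_\ell=\Big\lceil c_\varphi\theta^{-1}j_{s_\ell}\,m^{\rho_\ell}K_{\ell-1}^{10hs_\ell}\Big\rceil\quad(2\le\ell\le k).
\end{equation}
By induction, $K_\ell=O(m^{2\rho_\ell}T^{C})$. In particular, $K_k=O(m^{\delta_0}T^{C})$.

Call a matrix $M$ on $\mathbb R^{F}$ \emph{$(S,K)$-flat} if $0\preceq M\preceq I$, it vanishes outside $D\times D$, it is block diagonal over the $S$-cells, and $M(e,e)\le K/|\cC_S(e)|$ for all $e$. Such a matrix has trace at most $K$ on each $S$-cell. Since it is PSD, it also satisfies the entrywise bound
\begin{equation}\label{eq:dom}
|M|\le KH_S^{D}.
\end{equation}
We will use the elementary inequality
\begin{equation}\label{eq:filter}
z(1-z^{s})^{2j_s}\le\theta^{2}\qquad(0\le z\le1).
\end{equation}
It is clear for $z\le\theta^{2}$. Otherwise it follows from $(1-z^{s})^{2j_s}\le1/(2j_sz^{s})$.

\begin{lemma}\label{lem:pair}
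Let $M$ be $(R,K)$-flat and $M'$ be $(R',K')$-flat, and put $S=R\cup R'$ and $\ell=|S|$. There is an $(S,K'')$-flat matrix $Q$ with $\|MM'-MM'Q\|\le\theta$, where
\[
K''=\begin{cases}
j_1KK'^{\,2}&\text{if one of $R,R'$ contains the other},\\
j_{s_\ell}(KK'^{\,2})^{s_\ell}m^{\rho_\ell}&\text{if $R,R'$ are incomparable}.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $s=1$ in the first case and $s=s_\ell$ in the second. Put $V=M'M^{2}M'$ and $Q=I-(I-V^{s})^{j_s}$. Then $0\preceq Q\preceq I$, the matrix $Q$ has the required support and block structure, and $Q\preceq j_sV^{s}$. By \eqref{eq:filter},
\[
\|MM'(I-Q)\|^{2}=\|(I-Q)V(I-Q)\|\le\theta^{2}.
\]
Since $M^{2}\preceq M$, the matrix $M^{2}$ is $(R,K)$-flat. Applying \eqref{eq:dom} to each factor gives
\[
V^{s}(e,e)\le(KK'^{\,2})^{s}\,(Y^{D}_{R',R})^{s}(e,e).
\]
In the first case, $Y^{D}_{R',R}\le H_{R'}H_RH_{R'}=H_S$ entrywise. In the second case, use \eqref{eq:mix}.
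\end{proof}

\begin{lemma}\label{lem:rank}
If $W$ is flat, then the restriction of $X_S$ to each $\cY_{S,\cC}$ has at most $b_{|S|}$ singular values above $\eta/2$.
\end{lemma}

\begin{proof}
We may assume that $|S|\ge2$. Expand each term of $X_S$ into products
\[
\varphi_i\,P_{R_0}\Gamma P_{R_1}\Gamma\cdots\Gamma P_{R_i},\qquad i<h,\quad R_0,\dots,R_i\subsetneq S .
\]
A product whose sets have union $U_0$ occurs once for every $U$ with $U_0\subseteq U\subseteq S$, with sign $(-1)^{|S\setminus U|}$. Here $U=S$ corresponds to $G_S^{-}$. These signs cancel unless $U_0=S$. Thus $X_S$ is a combination of at most $c_\varphi$ matrices, with coefficients of total absolute value at most $c_\varphi$. Each of these matrices has the form
\begin{equation}\label{eq:word}
W_{R_0}^{\top}M_{R_1}\cdots M_{R_{i-1}}W_{R_i},\qquad M_R=W_RW_R^{\top},
\end{equation}
where $i\ge1$ and $R_0,\dots,R_i$ are proper subsets of $S$ with union $S$.

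Let $Q_R=I-(I-M_R)^{j_1}$. By \eqref{eq:filter}, $\|W_R-Q_RW_R\|\le\theta$. Up to an error $2\theta$, we may therefore replace \eqref{eq:word} by
\[
W_{R_0}^{\top}\big(Q_{R_0}M_{R_1}\cdots M_{R_{i-1}}Q_{R_i}\big)W_{R_i}.
\]
By \eqref{eq:flat} and $j_1\le K_1$, both $M_R$ and $Q_R$ are $(R,K_{|R|}^{2})$-flat.

Read the product in parentheses from left to right. We claim that its first $t$ factors have a product within $(t-1)\theta$ of $V_tQ_t$, where $\|V_t\|\le1$ and $Q_t$ is $(U_t,\Lambda_t)$-flat. Here $U_t$ is the union of the first $t$ sets, and $\Lambda_t$ is bounded below. For $t=1$, take $V_1=I$ and let $Q_1$ be the first factor. If $M'$ is the $t$-th factor, apply Lemma \ref{lem:pair} to $Q_{t-1}$ and $M'$, call the resulting flat matrix $Q_t$, and put $V_t=V_{t-1}Q_{t-1}M'$. This proves the claim.

We show by induction that $\Lambda_t\le K_\ell^{5t}$, where $\ell=|U_t|$. This holds for $t=1$. If $U_{t-1}$ and the new set are nested, then
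\[
\Lambda_t\le j_1\Lambda_{t-1}K_\ell^{4}\le K_\ell^{5t}.
\]
If they are incomparable, both have fewer than $\ell$ elements, and \eqref{eq:b} gives
\begin{equation}\label{eq:jump}
\Lambda_t\le j_{s_\ell}K_{\ell-1}^{5hs_\ell}m^{\rho_\ell}\le K_\ell .
\end{equation}

Now let $\ell=|S|$, and consider the first step at which $U_t=S$. All the sets are proper subsets of $S$, so this step joins incomparable sets, and the first bound in \eqref{eq:jump} applies. Every later step is nested and multiplies $\Lambda_t$ by at most $j_1K_{\ell-1}^{4}\le K_{\ell-1}^{5}$. The last matrix $Q_t$ is therefore $(S,\Lambda)$-flat with
\[
\Lambda=j_{s_\ell}K_{\ell-1}^{10hs_\ell}m^{\rho_\ell}.
\]
On one $S$-cell it has trace at most $\Lambda$, hence at most $\Lambda/\theta$ eigenvalues above $\theta$.

All the matrices involved are block diagonal over the $S$-cells. On each cell, \eqref{eq:word} is thus within $(h+2)\theta$ of a matrix of rank at most $\Lambda/\theta$. Summing the terms, the restriction of $X_S$ is within $c_\varphi(h+2)\theta=\eta/2$ of a matrix of rank at most $c_\varphi\Lambda/\theta\le b_\ell$.
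\end{proof}

The next lemma is the usual analysis of the randomized power method \citep{hmt11}. We include its short proof.

\begin{lemma}\label{lem:power}
Let $X$ be a symmetric matrix of order at most $2^{k}m$ with at most $b$ singular values above $\eta/2$. Let $\Omega$ be standard Gaussian with $b$ columns, and let $\Pi$ project onto the range of $X^{p}\Omega$. If $p$ is a large enough multiple of $\log m$, then $\|(I-\Pi)X\|\le\eta$ w.h.p.
\end{lemma}

\begin{proof}
By rotation invariance, assume that $X=\operatorname{diag}(X_1,X_2)$, where $X_1$ has order $r\le b$ and $\|X_2\|\le\eta/2$. The case $r=0$ is trivial. Split the first $r$ columns of $\Omega$ accordingly into a square block $\Omega_1$ and a block $\Omega_2$. A unit vector $y=(y_1,y_2)$ with $\Pi y=0$ satisfies $\Omega_1^{\top}X_1^{p}y_1=-\Omega_2^{\top}X_2^{p}y_2$. Hence
\[
\|X^{p}y\|\le\big(1+\|\Omega_1^{-1}\|\|\Omega_2\|\big)(\eta/2)^{p}.
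\]
Each row of $\Omega_1^{-1}$ has norm equal to the reciprocal of the distance from one column of $\Omega_1$ to the span of the others. This distance is distributed as $|N(0,1)|$. The factor in parentheses is therefore $m^{O(1)}$ w.h.p., which is at most $2^{p}$. By Jensen's inequality, $\|Xy\|\le\|X^{p}y\|^{1/p}\le\eta$. Thus $\|X(I-\Pi)\|\le\eta$, and we take transposes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:refit}]
Apply Lemmas \ref{lem:rank} and \ref{lem:power} to every $S$ and every cell. W.h.p., $\|(I-\Pi_S)X_S\|\le\eta$ for all $S$, and Lemma \ref{lem:contract} gives \eqref{eq:contract}.

On each cell, $\Pi_S$ has rank at most $b_{|S|}$. The rank of $N_S$ there is at most the number of columns of $W_S$ assigned to the cell. This proves the bound on the widths. The columns of $W^{+}$ lie in the range of $W$, so every zero row of $W$ stays zero, and $W^{+}$ is a dictionary.

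Each row of $W$ or $W^{+}$ has $O(K_k)$ stored entries, and the coefficient spaces have dimension at most $2^{k}m$. Since $\varphi$ has constant degree, applying any matrix in \eqref{eq:G} or \eqref{eq:XN} costs $O(mK_k)$. Block diagonality lets one product serve all cells at once. For instance, applying $N_S$ to the sum over all cells of their $i$-th coordinate vectors in $\cY_S$ gives the $i$-th column for every cell. A refit thus needs $O(K_k\log m)$ products, and Gram--Schmidt orthogonalization in all cells costs $O(mK_k^{2})$.

Finally, by \eqref{eq:PhiPsi}, applying $\Phi$, $\Psi$ or a transpose takes $O(1)$ products with $W$, $W^{+}$, the projectors $\Pi_S$ and their transposes. We store each $\Pi_S$ through its orthonormal bases on the cells.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fact}]
Let $W^{(i)}$ be the dictionary after $i$ rounds, and let $D^{(i)}\subseteq D$ be the set of rows not yet pruned. Pruning does not increase $\|W_S\|$, so each $W^{(i)}$ is a flat dictionary. Its widths are at most $1+ib_\ell\le2Tb_\ell$. Theorem \ref{thm:refit} therefore applies in every round, and since $T\le m$ it succeeds in all of them w.h.p.

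Before pruning, the squared row norms of block $S$ sum to at most $2Tb_{|S|}$ on each cell $\cC$. At most $2Tb_{|S|}|\cC|/K_{|S|}$ rows of $\cC$ can thus violate \eqref{eq:flat} for this $S$. Over all $S$ and all $T+1\le2T$ prunings, the number of lost rows is at most
\[
2T\cdot2^{k}\cdot\frac{2T}{2^{k+4}T^{2}}\,|F|=\frac{|F|}{4}.
\]
So $D^{*}=D^{(T)}$ has at least $|F|/4$ rows. The matrix $W=W^{(T)}$ has at most $2^{k}\cdot n\cdot2Tb_k\le nK_k$ columns, each of norm at most one. Together with Theorem \ref{thm:mix}, this proves (a).

For (b), we show by induction that
\begin{equation}\label{eq:inv}
I_{D^{(i)}}A_F=W^{(i)}(L_iA_F+Z_i),\qquad\|L_i\|\le2\cdot4^{k},\qquad\|Z_i\|\le2^{-i}\|A\|_{\mathrm F}.
\end{equation}
For $i=0$, take $L_0=0$. The coordinate of $Z_0x$ for a $\{j\}$-cell $\cC$ with common column $v$ is $x_v$ times the norm of $(a_{ej})_{e\in\cC\cap D}$. Then \eqref{eq:inv} holds.

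Suppose that it holds for $i$. Multiplying \eqref{eq:contract} on the right by $L_iA_F+Z_i$ gives
\[
I_{D^{(i)}}A_F=W^{+}\big((\Phi I_{D^{(i)}}+\Psi L_i)A_F+\Psi Z_i\big).
\]
Pruning multiplies both sides on the left by $I_{D^{(i+1)}}$. Hence \eqref{eq:inv} holds for $i+1$ with $L_{i+1}=\Phi I_{D^{(i)}}+\Psi L_i$ and $Z_{i+1}=\Psi Z_i$. Since $2^{-T}\|A\|_{\mathrm F}\le\sqrt\lambda$, part (b) follows.

The $T$ rounds cost $O(TmK_k^{2}\log m)$, and the recursion for $L_i$ applies $L_T^{\top}$ in $O(TmK_k)$ operations. It remains to substitute $K_k=O(m^{\delta_0}T^{C})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\delta<1$. If $m$ is bounded by a constant or $T>m$, return $\widehat\tau_e=1$ for all $e$. Otherwise take $\delta_0=\delta/4$ and $E=[m]$. While $E$ is nonempty, apply Theorem \ref{thm:fact}, set
\[
\widehat\tau_e=(1+4^{2k+1})\|W_{e\cdot}\|^{2}\qquad(e\in D^{*}),
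\]
and remove $D^{*}$ from $E$. By Theorem \ref{thm:bound}, $\widehat\tau_e\ge\tau_e$.

Each iteration removes a fraction at least $c\,m^{-\delta_0}$ of $E$, so there are $O(m^{\delta_0}\log m)$ iterations. W.h.p.\ all of them succeed. The estimates sum to $O(nm^{2\delta_0}T^{C}\log m)$, and the total cost is $O(m^{1+3\delta_0}T^{C}\log^{2}m)$.
\end{proof}

\subsection{Proofs in Section \ref{sec:app}}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
We use the matrix Chernoff bound in the following form \citep[Theorem 1.1]{tropp12}. Suppose that independent random PSD matrices of order $n$ have norm at most $r$ and expectations summing to $I$. Then their sum lies between $(1-\varepsilon)I$ and $(1+\varepsilon)I$, except with probability at most $2n\exp(-\varepsilon^{2}/(3r))$.

Run Theorem \ref{thm:main} with $\delta/2$, and let $r=c\,\varepsilon^{2}/\log m$ for a small constant $c$. Keep row $e$ with probability $p_e=\min\{1,\widehat\tau_e/r\}$, and rescale it by $p_e^{-1/2}$. Conjugate the terms of $\widetilde A^{\top}\widetilde A+\lambda I$ by $(A^{\top}A+\lambda I)^{-1/2}$. A term with $0<p_e<1$ then has norm at most $\tau_e/p_e\le r$, and $p_e=0$ only for zero rows. The remaining terms are deterministic and can be split into equal parts of norm at most $r$. The first display follows. By the scalar Chernoff bound, $O(\sum_ep_e+\log m)$ rows are kept w.h.p.

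For the second display, both quadratic forms depend only on the projection of $x$ onto the row space of $A$. On that space, $\lambda\|x\|^{2}\le\|Ax\|^{2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dep}]
We may assume that $\delta<1$. For large $C$, the hypothesis implies that $m$ is large and $T\le m$. Apply Theorem \ref{thm:fact} with $E=[m]$ and $\delta_0=\delta/4$. By part (a) and the hypothesis, we may assume that $|D^{*}|\ge2\cdot16^{k+1}\|W\|_{\mathrm F}^{2}$.

Let $g\in\mathbb R^{F}$ have independent uniform signs on $D^{*}$ and zeros elsewhere. The expectation of $\|W^{\top}g\|^{2}$ is $\|W\|_{\mathrm F}^{2}$. By Markov's inequality, among $O(\log m)$ draws we find w.h.p.\ one with
\[
\|W^{\top}g\|\le4^{-k-1}\|g\| .
\]
Put $w=g-L^{\top}W^{\top}g$, extended by zeros outside $F$. Then $\|w\|\ge\|g\|/2>0$. Transposing part (b) gives $A^{\top}w=Z^{\top}W^{\top}g$, so
\[
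\|A^{\top}w\|\le\sqrt\lambda\,4^{-k-1}\|g\|\le\sqrt\lambda\,\|w\| .
\]
Return $w/\|w\|$.
\end{proof}

\end{document}
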